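# The algebraic Kirchberg–Phillips problem and the Cartan determinant conjecture in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic 2, we prove that det(Id − M_E) is a Morita invariant of purely infinite simple Leavitt path algebras of finite graphs. In particular, L₂ is not isomorphic to its Cuntz splice, and the algebraic Kirchberg–Phillips question has a negative answer. We also prove the Cartan determinant conjecture over algebraically closed fields of characteristic 2.

## 1. Introduction

Let $E$ be a finite graph with adjacency matrix $M_E$, and put $\Delta(E)=\det(\mathrm{Id}-M_E)$. The Leavitt path algebra $L_k(E)$ has $K_0=\operatorname{coker}(\mathrm{Id}-M_E^t)$, so $K_0$ determines $|\Delta(E)|$.

The *algebraic Kirchberg–Phillips question* asks whether the purely infinite simple algebras $L_k(E)$ are classified by $(K_0,[1])$; see [ALPS, AAS, CH]. Its test case is the pair $L_2$, $L_{2-}$, with adjacency matrices
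$$(2)\qquad\text{and}\qquad\begin{pmatrix}2&1&0\\1&1&1\\0&1&1\end{pmatrix}.$$
Both algebras have $K_0=0$, while $\Delta=-1$ and $\Delta=+1$ respectively.

**Previous results.** Abrams, Louly, Pardo and Smith [ALPS] proved classification under the extra hypothesis $\Delta(E)=\Delta(F)$. Cortiñas and Montero [CM] removed that hypothesis up to polynomial homotopy. The known negative results require additional structure. There is no $*$-isomorphism $L_2\cong L_{2-}$ over $\mathbb Z$ [JS], and no unital graded homomorphism between these algebras [AC]. Bilich and Dor-On [BD] recently identified graded Morita equivalence with strong shift equivalence. To our knowledge, the ungraded question was open over every field and over $\mathbb Z$.

The *Cartan determinant conjecture* says that a finite-dimensional algebra of finite global dimension has Cartan determinant $+1$. Known cases include global dimension two [Za], positively graded algebras [Wi], quasi-hereditary algebras [BF], and representation-finite algebras [En, CG]. See [LSZ] for its status and a dg version.

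**New results.**

**Theorem A.** *Let $\operatorname{char}k=2$, and let $E,F$ be finite graphs with $L_k(E)$ and $L_k(F)$ purely infinite simple.*

1. *These rings are Morita equivalent if and only if their $K_0$-groups are isomorphic and $\Delta(E)=\Delta(F)$.*
2. *They are isomorphic if and only if their pairs $(K_0,[1])$ are isomorphic and $\Delta(E)=\Delta(F)$.*

*In particular, $L_2$ and $L_{2-}$ are not Morita equivalent over $k$, nor over $\mathbb Z$.*

Call a smooth proper dg category $\mathcal A$ *cellular* if the class of its diagonal bimodule lies in the image of $K_0(\mathcal A^{op})\otimes K_0(\mathcal A)$. The class of the identity functor then factors through some $\operatorname{perf}(k^n)$. Splitting the resulting idempotent integer matrix gives functors
$$g:\mathcal A_0=\operatorname{perf}(k^r)\to\mathcal A,\qquad f:\mathcal A\to\mathcal A_0,\qquad [gf]=[\mathrm{id}],\quad [fg]=[\mathrm{id}], \tag{1}$$
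where brackets denote $K_0$-classes of bimodules. Thus $K_0(\mathcal A)=\mathbb Z^r$. The Euler form $\chi_{\mathcal A}$ has matrix $[g^Rg]$, with inverse $[ff^R]$, so $\det\chi_{\mathcal A}=\pm1$.

**Theorem B.** *If $\operatorname{char}k=2$ and $\mathcal A$ is cellular, then $\det\chi_{\mathcal A}=1$. In particular, the Cartan determinant conjecture holds over algebraically closed fields of characteristic 2.*

The second assertion follows from the first. Such an algebra has a finite resolution by external products of projectives, so it is cellular, and its Cartan matrix represents $\chi$.

**Theorem C.** *Let $k$ be algebraically closed, of any characteristic. Let $E,F$ be finite strongly connected graphs with spectral radii greater than 1. Suppose $L_k(E)$ and $L_k(F)$ are $k$-linearly Morita equivalent and $\Delta(E)\ne0$. Then there are a cellular $\mathcal X$ and an integer $m\geq1$ with*
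$$\Delta(E)\Delta(F)=m^2\det\chi_{\mathcal X}.$$

We do not settle either problem in characteristic different from 2. There, Theorem C reduces the invariance of $\Delta$ to the analogue of Theorem B.

**Method.** Tabuada [Ta] presents Leavitt path algebras as dg quotients and obtains $\mathrm{Id}-M_E^t$ from the kernel, at the level of noncommutative motives. We read the same matrix as the *Euler form* of a kernel. Its determinant then has a sign that is independent of bases. Sections 2–3 place the kernels for $E$ and $F$ inside one smooth proper category. Sections 4–6, which have independent notation, determine the sign by evaluating an additive invariant on the motivic equivalence (1).

## 2. Descending a Morita equivalence to path algebras

Assume the hypotheses of Theorem C. Modules are right modules unless stated otherwise.

Write $L=L_k(E)$. Let $A\subset L$ be the path algebra, $I$ its arrow ideal, $D$ the span of the vertices, and $V$ the span of the edges. Let $B$ be the span of the ghost paths $\nu^*$, graded by length. Primes denote the corresponding objects for $F$. We use these standard facts [AAS, Gr].

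- **(a)** $L$ is $\mathbb Z$-graded and spanned by the elements $\mu\nu^*$. Paths are linearly independent, as are ghost paths, and $\sum_{|\nu|=n}\nu\nu^*=1$. For each $a\in L$ there is $c$ with $aI^{n+c}\subset I^n$ for all $n\ge0$.
- **(b)** Finitely generated projective $L$-modules are direct sums of modules $vL$, with $v$ a vertex.
- **(c)** Submodules of projective left or right $A$-modules are direct sums of vertex projectives. Submodules of finite codimension in finitely generated modules are finitely generated.
- **(d)** The vertex simple $S_v$ is resolved by $\bigoplus_{s(e)=v}r(e)A\to vA$. Hence $S_v\otimes_A^{\mathbf L}L=0$ and $\chi(S_v,S_w)=(\mathrm{Id}-M_E)_{vw}$.

Fix a Morita context ${}_LX_{L'}$, ${}_{L'}Y_L$ with $XY=L$ and $YX=L'$.

**Proposition 2.1.** *For $x\in X$ and $y\in Y$, there is $d$ with $xA'yI^d\subset A$.*

*Proof.* **Step 1: a derivation.** Regard $L\otimes_DL=\bigoplus_vLv\otimes vL$ as a sub-bimodule of $L\otimes_kL$. The formulas
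$$\delta(v)=0,\qquad\delta(e)=s(e)\otimes e,\qquad\delta(e^*)=-e^*\otimes s(e)$$
respect the Cuntz–Krieger relations, so they define a derivation $\delta:L\to L\otimes_DL$. Evaluating on the spanning elements in (a) gives
$$\delta(a)\equiv-\sum_\nu a\nu\otimes\nu^*\pmod{A\otimes L}. \tag{2}$$
The sum runs over all paths, including vertices. It is finite modulo $A\otimes L$.

Write $1_{L'}=\sum y_ix_i$. For a path $f_1\cdots f_n$ of $F$,
$$xf_1\cdots f_ny=\sum(xy_{i_0})(x_{i_0}f_1y_{i_1})\cdots(x_{i_{n-1}}f_ny_{i_n})(x_{i_n}y).$$
The factors belong to a fixed finite set. By the Leibniz rule, there is a finite-dimensional $\Phi\subset L$ such that
$$\delta(xA'y)\subset L\otimes U,\qquad U=\Phi+\sum_i\Phi x_iA'y. \tag{3}$$

**Step 2: an injectivity property of $U$.** We find finitely many pairs $(c,v)$, with $v$ a vertex and $c\in Lv$, such that for each $0\ne z\in U$ some $zc$ acts injectively on $vL$ by left multiplication.

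First, any nonzero $a\in A'w$, with $w$ a vertex, acts injectively on $wL'$. Indeed, its lowest homogeneous component $a_0$ satisfies $\mu^*a_0\in k^\times w$ for some path $\mu$, and we compare lowest degrees. Since $Y$ is flat over $L'$, the element $a$ also acts injectively on $wY$.

Write $1_L=\sum x'_jy'_j$. All the spaces $y'_iUx'_j$ lie in $\Phi'A'\Phi'$ for some finite-dimensional $\Phi'\subset L'$. By (a), there is $l$ with $y'_iUx'_jI'^l\subset A'$ for all $i,j$.

For each path $\nu$ of length $l$ in $F$, use (b) to choose a vertex $v_\nu$ and an element $b_\nu\in r(\nu)Yv_\nu$ acting injectively on $v_\nu L$. Take the pairs $(x'_j\nu b_\nu,v_\nu)$. If $z\neq0$, then some $y'_izx'_j\nu$ is a nonzero element of $A'r(\nu)$. Hence $zx'_j\nu b_\nu$ acts injectively on $v_\nu L$.

**Step 3: $U\cap B$ is finite-dimensional.** Let $c_0$ bound the degrees occurring in the elements $c$. Suppose $0\neq z\in U\cap B_{\ge n}$. For the appropriate $(c,v)$ and all large $N$, multiplication by $zc$ embeds $vA_N$ in $A_{\le N-n+c_0}$.

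Let $\lambda>1$ be the spectral radius of $M_E$. Perron–Frobenius theory gives positive constants $c_1,c_2$ with
$$\dim vA_N\ge c_1\lambda^N,\qquad\dim A_{\le N-n+c_0}\le c_2\lambda^{N-n+c_0}.$$
This bounds $n$. So $U\cap B$ embeds in $B/B_{\ge n}$ for large $n$, and therefore lies in some $B_{<d}$.

**Step 4.** Let $a\in xA'y$, and let $\xi$ be a linear functional on $L/A$. By (2) and (3),
$$\sum_\nu\xi(a\nu)\nu^*\in U\cap B\subset B_{<d}.$$
Thus $\xi(a\nu)=0$ whenever $|\nu|\ge d$. Since $\xi$ is arbitrary, $aI^d\subset A$. ∎

**Proposition 2.2.** *There are sub-bimodules ${}_{A'}P_A\subset Y$ and ${}_AQ_{A'}\subset X$ such that:*

1. *$P_A$ and $Q_{A'}$ are finitely generated projective;*
2. *$J=QP$ and $J'=PQ$ satisfy $I^n\subset J\subset I$ and $I'^n\subset J'\subset I'$ for some $n$;*
3. *multiplication gives $Q\otimes_{A'}P\cong J$ and $P\otimes_AQ\cong J'$;*
4. *$Q$ is finitely generated as a left $A$-module.*

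*Proof.* Identify $Y$ with $\bigoplus v_iL$ and put $P_0=\bigoplus v_iA$. The coordinate functions are elements of $X$. By Proposition 2.1, for large $d$ the bimodule $P_1=A'P_0I^d$ lies between $P_0I^d$ and $P_0$. By (c) and (d), it is finitely generated projective over $A$, and $P_1\otimes_AL=Y$. The same holds for every $P_1I^n$. Construct $Q_1$ symmetrically.

The right $A$-module $Q_1P_1$ is finitely generated. By (a), $Q_1P\subset I$ for $P=P_1I^n$ with $n$ large. Likewise, $PQ\subset I'$ for $Q=Q_1I'^{n'}$ with $n'$ large.

We have $JL=QY=L$. Writing $1=\sum j_ia_i$ with $j_i\in J$ and applying (a) shows that $J$ contains a power of $I$. Since $Q$ is flat, $Q\otimes_{A'}P$ embeds in $Q\otimes_{A'}Y=X\otimes_{L'}Y=L$. Together with the symmetric arguments, this proves (1)–(3).

The nonzero left $A'$-module $P$ embeds in $\operatorname{Hom}_{A'}(Q,A')$, so by (c) it has a summand $A'w$. Then $Qw$ is a summand of the left ideal $J$, and hence is finitely generated.

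Whenever $Qw$ is finitely generated, so is its finite-codimensional submodule
$$QI'w\cong\bigoplus_{r(f)=w}Qs(f).$$
Strong connectivity of $F$ now gives (4). ∎

## 3. Proof of Theorem C

A complex is called finite-dimensional if its total cohomology is.

### 3.1 A triangular model

Put
$$\Lambda=\begin{pmatrix}A&Q\\P&A'\end{pmatrix},\qquad\Gamma=A'/J',$$
and let $e,e'$ be the diagonal idempotents of $\Lambda$. Then $\Gamma=\Lambda/\Lambda e\Lambda$, and Proposition 2.2 gives a projective resolution
$$0\to P\otimes_Ae\Lambda\to e'\Lambda\to\Gamma\to0.$$
It follows that $\operatorname{RHom}(e\Lambda,\Gamma)=0$, that $\operatorname{RHom}(\Gamma,\Gamma)=\Gamma$, and that
$$\operatorname{RHom}(\Gamma,e\Lambda)=N[-1],\qquad N=\operatorname{coker}\big(Q\hookrightarrow\operatorname{Hom}_A(P,A)\big).$$
Thus $e\Lambda\oplus\Gamma[-1]$ is a tilting complex. By [Ri], $\Lambda$ is derived equivalent to $\begin{pmatrix}A&N\\0&\Gamma\end{pmatrix}$, and hence to
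$$\Lambda_2=\begin{pmatrix}M_2(A)&N^{\oplus2}\\0&\Gamma\end{pmatrix}.$$

### 3.2 A finite-dimensional model

By Proposition 2.2(4), the left $A$-module $N$ is finitely presented. Choose a finite-dimensional $D$-$\Gamma$-sub-bimodule $N_0$ generating it, and put $N_n=A_{\le n}N_0$. For large $n$ the sequence
$$0\to A\otimes_DV\otimes_DN_n\to A\otimes_DN_{n+1}\to N\to0 \tag{4}$$
is exact, where the first map is $a\otimes v\otimes x\mapsto av\otimes x-a\otimes vx$. Injectivity follows by considering the top degree in $A$. The cokernel of this map is generated by $N_0$ and satisfies all relations of $N$ of degree at most $n+1$, so it equals $N$.

Fix such an $n$, and define
$$G=\begin{pmatrix}D&V\oplus Dz\\0&D\end{pmatrix},\qquad\bar N=\binom{N_{n+1}}{N_n},\qquad W=\begin{pmatrix}G&\bar N\\0&\Gamma\end{pmatrix}.$$
Here $G$ is a path algebra with one extra arrow $z_v$ for each vertex of $E$. On $\bar N$, the space $V$ acts by multiplication and $z$ acts by inclusion.

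Inverting the arrows $z_v$ gives a universal localization $G\to M_2(A)$. It is a homological epimorphism because $G$ is hereditary [KS]. In the standard projective resolution of $\bar N$, the terms involving $z$ cancel after localization, leaving (4). Therefore $M_2(A)\otimes_G^{\mathbf L}\bar N=N^{\oplus2}$.

Let $\epsilon\in W$ be the unit of $G$. Under the evident map $W\to\Lambda_2$, we have
$$\Lambda_2\simeq\big(M_2(A)\otimes_G^{\mathbf L}\epsilon W\big)\oplus(1-\epsilon)W$$
as right $W$-modules. Hence $\Lambda_2\otimes_W^{\mathbf L}\Lambda_2\simeq\Lambda_2$. The induced functor
$$\pi:D(W)\to D(\Lambda_2)\simeq D(\Lambda)$$
therefore has a fully faithful right adjoint $\pi_*$, which preserves finite-dimensionality.

For $M\in D^b(\operatorname{mod}W)$ there is a triangle
$$M\epsilon\otimes_G^{\mathbf L}\epsilon W\to M\to M\otimes_W^{\mathbf L}\Gamma.$$
Its first term is perfect, $\Gamma=(1-\epsilon)W$ is projective, and $W\to\Gamma$ factors through $\Lambda_2$. We obtain two consequences.

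- **(i)** If $\pi M$ is perfect, then $M$ is perfect.
- **(ii)** $\pi M$ lies in the thick subcategory generated by $e\Lambda$ and the simple $\Gamma$-modules $S'_w$.

### 3.3 The category $\mathcal X$

Define
$$\mathcal X=\{M\in\operatorname{perf}W:\pi M\in\operatorname{thick}(e'\Lambda)\}.$$
It is proper. We claim that its inclusion in $D^b(\operatorname{mod}W)$ has a right adjoint.

For $M'\in D(\Lambda)$, let $c(M')$ be the cone of $M'e'\otimes_{A'}^{\mathbf L}e'\Lambda\to M'$. Then $c(M')e'=0$. The objects for which $M'e'$ is perfect over $A'$ and $c(M')$ is finite-dimensional form a thick subcategory.

This subcategory contains $e\Lambda$, since $c(e\Lambda)=A/J$. It also contains each $S'_w$, because $T'_w=S'_w\otimes_{A'}^{\mathbf L}e'\Lambda$ is finite-dimensional. Indeed, $T'_we'=S'_w$ and $T'_we=wP/wI'P$, and $I'P\supset J'P=PJ$.

By (ii), $c(\pi M)$ is finite-dimensional for every $M\in D^b(\operatorname{mod}W)$. By (i), the fibre of $M\to\pi_*c(\pi M)$ lies in $\mathcal X$. The target is right orthogonal to $\mathcal X$. This proves the claim.

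The bounded derived category of a finite-dimensional algebra over a perfect field is smooth [ELS], and dg localizations preserve smoothness [Ke]. Hence $\mathcal X\simeq D^b(\operatorname{mod}W)/\mathcal X^\perp$ is smooth.

Its diagonal therefore defines a class in $K_0(W^{op}\otimes W)$, a group generated by external products. Applying the retraction $\operatorname{perf}W\to\mathcal X$ in both variables shows that $\mathcal X$ is cellular.

### 3.4 The determinant

Let $r$ and $r'$ be the numbers of vertices of $E$ and $F$. The group $K_0(\mathcal X)$ embeds in $K_0(W)=\mathbb Z^{2r+r'}$. The $r$ simple modules of $A/J=\Lambda/\Lambda e'\Lambda$ give independent functionals $\chi(\pi(-),S_v)$ that vanish on it. So $K_0(\mathcal X)$ has rank at most $r+r'$.

Let $Z_v\in\operatorname{perf}W$ be the cone of the map of projectives given by $z_v$. Then $\pi Z_v=0$, so $Z_v\in\mathcal X$. Counting paths in $G$ gives
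$$\chi(Z_v,Z_w)=(\mathrm{Id}-M_E)_{wv}.$$
By (i), the objects $T_w=\pi_*T'_w$ also lie in $\mathcal X$. Adjunction and (d) give
$$\chi(Z_v,T_w)=0,\qquad\chi(T_v,T_w)=(\mathrm{Id}-M_F)_{vw}.$$

The Gram determinant of these $r+r'$ objects is $\Delta(E)\Delta(F)$. It is nonzero, because $|\Delta(F)|=|\Delta(E)|$. Their classes therefore span a subgroup of some finite index $m$ in $K_0(\mathcal X)$, and the Gram determinant equals $m^2\det\chi_{\mathcal X}$. ∎

## 4. Interchanging traces

From now on, categories are ∞-categories.

Let $\mathcal L\mathcal I$ be the realization of the cyclic nerve of a category $\mathcal I$. Endomorphisms give points of this space. A pair of opposite arrows $f,g$ gives a path from $fg$ to $gf$. The functor $\mathcal L$ preserves products and sends a groupoid to its free loop space.

A point $\lambda\in\mathcal L\mathcal I$ determines $\lambda^{op}\in\mathcal L(\mathcal I^{op})$. For a groupoid, the identification $\mathcal I^{op}\simeq\mathcal I$ turns $\lambda^{op}$ into the reversed loop $\bar\lambda$.

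A symmetric monoidal category $\mathcal U$ is *rigid* if every object is dualizable. In that case the trace is a natural map $\mathcal L\mathcal U\to\operatorname{Map}(\mathbf1,\mathbf1)$. For $y:\mathcal I\to\mathcal U$, write $\operatorname{tr}_\lambda y$ for the trace of $y(\lambda)$.

Let $\mathbf C$ be a symmetric monoidal $(\infty,2)$-category in which all objects have duals and all 1-morphisms have both adjoints. Put $\Omega\mathbf C=\operatorname{End}_{\mathbf C}(\mathbf1)$. Let $\operatorname{Lax}(\mathcal I)$ be the category of functors $\mathcal I\to\mathbf C$ and transformations $\phi:x\to y$ with structure cells $\phi_jx(u)\Rightarrow y(u)\phi_i$. Define $\operatorname{Oplax}(\mathcal I)$ using the opposite cells. We use the following facts from [JFS] and [HSS, §2].

- **(L1)** Functors $\mathcal J\to\operatorname{Lax}(\mathcal I)$ are the same as functors $\mathcal I\to\operatorname{Oplax}(\mathcal J)$.
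- **(L2)** Both categories are rigid. For $\mathcal I=[1]$ this is the dualizability criterion for arrows, and the general case follows by taking limits.
- **(L3)** Endomorphisms of the unit are functors $\mathcal I\to\Omega\mathbf C$ in $\operatorname{Oplax}(\mathcal I)$, and functors $\mathcal I^{op}\to\Omega\mathbf C$ in $\operatorname{Lax}(\mathcal I)$.

Let $x:\mathcal I\times\mathcal J\to\mathbf C$ be a functor, and let $\lambda\in\mathcal L\mathcal I$ and $\mu\in\mathcal L\mathcal J$. Taking traces in $\operatorname{Oplax}(\mathcal J)$ and $\operatorname{Lax}(\mathcal I)$ gives functors
$$\operatorname{Tr}_\lambda x:\mathcal J\to\Omega\mathbf C,\qquad\operatorname{Tr}'_\mu x:\mathcal I^{op}\to\Omega\mathbf C.$$
On objects and equivalences, both constructions are the pointwise trace.

For a morphism $\phi$ of families over a circle, $\operatorname{Tr}(\phi)$ is the usual map built from the unit and counit of $\phi\dashv\phi^R$ [HSS, §2.1]. The map $\operatorname{Tr}'(\phi)$ is given by the same formula with 2-cells reversed. Hence
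$$\operatorname{Tr}'(\phi)\simeq\operatorname{Tr}(\phi^L). \tag{5}$$

The next lemma is a form of the secondary trace formula [BN, CP]. We include the proof because we need its naturality.

**Lemma 4.1.** *There is an equivalence*
$$\operatorname{tr}_\mu\operatorname{Tr}_\lambda x\simeq\operatorname{tr}_{\lambda^{op}}\operatorname{Tr}'_\mu x,$$
*natural in $(\mathcal I,\lambda)$, $(\mathcal J,\mu)$, $x$ and $\mathbf C$.*

*Proof.* By (L1), a functor $[n]\to\operatorname{Lax}(\mathcal I)$ is a functor $\mathcal I\to\operatorname{Oplax}([n])$. Its trace along $\lambda$ is a functor $[n]\to\Omega\mathbf C$. This defines
$$\operatorname{Tr}_\lambda:\operatorname{Lax}(\mathcal I)\to\Omega\mathbf C.$$
As in [HSS], this functor is symmetric monoidal, because its construction is natural in $\mathbf C$ and preserves products. It therefore commutes with $\operatorname{tr}_\mu$.

The left side of the lemma is thus $\operatorname{Tr}_\lambda(Y)$, where $Y=\operatorname{Tr}'_\mu x$ is viewed as an endomorphism of the unit of $\operatorname{Lax}(\mathcal I)$. Under (L1), $Y$ becomes the composite
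$$\mathcal I\to(\Omega\mathbf C)^{op}\to\operatorname{Oplax}([1]).$$
The second functor is the symmetric monoidal inclusion of the fibre over $(\mathbf1,\mathbf1)$. So the trace of this composite is $\operatorname{tr}_{\lambda^{op}}Y$. Each step is natural in the stated data. ∎

For a presentably symmetric monoidal category $\mathcal V$, we take $\mathbf C$ to be the fully dualizable part $\mathbf C(\mathcal V)$ of its Morita 2-category of algebras and bimodules. Then $\Omega\mathbf C(\mathcal V)$ consists of the dualizable objects of $\mathcal V$.

Call a functor *multiplicative* if it is symmetric monoidal and preserves sifted colimits. It need not be exact. It preserves relative tensor products, so it induces a functor on $\mathbf C(-)$.

## 5. Coefficients that detect the sign

The following construction is modelled on the secondary Chern character [TV] and on covering homology [BCD].

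Let $R$ be a perfect $\mathbb F_2$-algebra. Put $\mathcal R=\operatorname{Mod}(R^{hC_2})$ and $K=R^{tC_2}$. We have
$$\pi_*R^{hC_2}=R[\theta],\qquad\pi_*K=R[\theta^{\pm1}],\qquad|\theta|=-1.$$
The compact objects of $\mathcal R$ form the thick subcategory of $\operatorname{Fun}(BC_2,\operatorname{perf}R)$ generated by the unit. Killing $\theta$ and inverting $\theta$ give jointly conservative functors
$$u:\mathcal R\to\operatorname{Mod}R,\qquad q:\mathcal R\to\operatorname{Mod}K.$$
On compact objects, $u$ forgets the action and $q$ is the Tate construction.

The functor $M\mapsto M\otimes_RM$, with the swap action, extends from perfect modules by filtered colimits to a symmetric monoidal functor $\mathsf P:\operatorname{Mod}R\to\mathcal R$. Its cross-effects are induced representations, so $q\mathsf P$ is exact. Checking after $u$ and $q$ shows that $\mathsf P$ is multiplicative.

The functor $q\mathsf P$ is base change along the Tate-valued Frobenius $\varphi:R\to K$. We need two results of Nikolaus and Scholze for $R=\mathbb F_2$.

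- **(F1)** Under $K\simeq\prod_n\Sigma^n\mathbb F_2$, the components of $\varphi$ are the Steenrod squares $Sq^n$ [NS, Theorem IV.1.15].
- **(F2)** The circle-equivariant $E_\infty$-extension $THH(\mathbb F_2)\to K$ of $\varphi$ is surjective on $\pi_2$. On homotopy groups it is the map $\tau_{\ge0}\mathbb Z^{tC_2}\to\mathbb F_2^{tC_2}$ [NS, §IV.2 and Corollary IV.4.13].

The group $BC_2$ acts on $\mathcal R$ and $K$ by translation, compatibly with $q$. Its nontrivial loop acts on a representation by the generator $\tau$ of $C_2$. The circle in (F2) acts through the nontrivial map $S^1/C_2\to BC_2$.

Let $X$ be a pointed circle or torus. Identify $X^\#=H^1(X;\mathbb F_2)\setminus\{0\}$ with the discrete space of non-null pointed maps $X\to BC_2$. For $w\in X^\#$, the family $p\mapsto w(p)\circ\varphi$ defines an $E_\infty$-map
$$\varphi_w:R\otimes X\to K.$$
Here $R\otimes X$ is the tensor in $E_\infty$-ring spectra, so $R\otimes S^1=THH(R)$.

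Using base change along the $\varphi_w$, and $q$, define
$$\mathcal V_X=\operatorname{Mod}(R\otimes X)\times_{\prod_{w\in X^\#}\operatorname{Mod}K}\prod_{w\in X^\#}\mathcal R.$$
The endomorphism spectrum of its unit is
$$\mathbb E_X=(R\otimes X)\times_{\prod_wK}\prod_wR^{hC_2}.$$
There is an $X$-family of multiplicative functors
$$F_X(p):\operatorname{Mod}R\to\mathcal V_X,\qquad M\mapsto\Big(M\otimes_{R,p}(R\otimes X),\ \big(w(p)\,\mathsf PM\big)_w\Big).$$
All of this is natural in $R$ and in pointed equivalences of $X$.

Write $T=S\times S'$ for the torus and $a,b$ for its two basic loops. Let $\alpha,\beta$ be the dual basis of $H^1(T;\mathbb F_2)$. Let $\eta$ be the generator of $\pi_1\mathbb S$.

**Lemma 5.1.** *We have $\pi_1\mathbb E_S=0$. There is a $GL_2(\mathbb Z)$-invariant homomorphism $\varepsilon:\pi_1\mathbb E_T\to R$, natural in $R$, with $\varepsilon(\eta)=1$.*

*Proof.* Since $R$ is perfect, $\pi_1THH(R)=\Omega^1_R=0$. The cell structure of $T$ gives
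$$R\otimes T=\big(THH(R)\otimes_RTHH(R)\big)\otimes_{THH(R)}R.$$
Hence $\pi_1(R\otimes T)=0$, and $\pi_2(R\otimes T)$ is generated by the images of $\pi_2THH(R)$ along the two circles. For $X=S$ or $T$, the Mayer–Vietoris sequence therefore gives
$$\pi_1\mathbb E_X=\operatorname{coker}\Big(\pi_2(R\otimes X)\to\prod_{w\in X^\#}\pi_2K\Big).$$
For $X=S$, the displayed map is Frobenius-semilinear and its image contains $\theta^{-2}$, by (F2). So it is surjective.

For $X=T$, consider either basic circle. One of the three classes $w$ restricts trivially to it. The restriction of $\varphi_w$ then factors through $R$, so it vanishes on $\pi_2$. The other two classes have equal restrictions. Since $2=0$, the sum of the three coordinates vanishes on the image of $\pi_2(R\otimes T)$. This sum defines $\varepsilon$, with values in $\pi_2K=R$. It is invariant because $GL_2(\mathbb Z)$ permutes the coordinates.

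To compute $\varepsilon(\eta)$, take $R=\mathbb F_2$ and put $\mathbb W=R\times_{\varphi,K}R^{hC_2}$. Then $\pi_1\mathbb W=\mathbb F_2$. The base point of $T$ gives a map $\mathbb W\to\mathbb E_T$, whose composite with $\varepsilon$ on $\pi_1$ is multiplication by $3=1$.

It remains to show that $\eta\ne0$ in $\mathbb W$. Otherwise the unit extends to $\mathbb S/\eta\to\mathbb W$. The bottom cohomology class $c:\mathbb S/\eta\to\mathbb F_2$ then has $\varphi c$ factoring through $\mathbb F_2^{hC_2}$. By (F1), this forces $Sq^2c=0$. But $Sq^2$ detects $\eta$. ∎

An object $Y=(Y_0,Y_\alpha)$ of $\mathcal V_S$ and a point $p\in S'$ determine an object
$$\psi(p)Y=\Big(Y_0\otimes_{R\otimes S,\,p}(R\otimes T);\quad Y_\alpha,\quad\beta(p)Y_\alpha,\quad\beta(p)\mathsf P(Y_0\otimes_{R\otimes S}R)\Big)$$
of $\mathcal V_T$. The last three entries correspond to $\alpha$, $\alpha+\beta$ and $\beta$. The first two of these are glued using the gluing equivalence of $Y$, and the third using the identification of $q\mathsf P$ with base change along $\varphi$.

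The $\psi(p)$ form a family of multiplicative functors, and by construction
$$F_T\simeq\psi\circ F_S. \tag{6}$$
Let $\mathcal B_r=B\operatorname{Aut}_{\mathcal V_S}(\mathbf1^{\oplus r})$, and define
$$\Psi:\mathcal L\mathcal B_r\to\Omega^\infty\mathbb E_T,\qquad\Psi(\gamma)=\operatorname{tr}_{(\gamma,b)}\psi.$$
We also write $\Psi$ for its restriction to the constant loops $\mathcal B_r$. This restriction sends an equivalence $h$ to a path, which we denote by $\Psi_*h$.

**Lemma 5.2.** *For $R\neq0$, $r\ge3$ and $C\in GL_r(\mathbb Z)$, we have $\varepsilon(\Psi_*C)=0$ if and only if $\det C=1$.*

*Proof.* The homomorphism $C\mapsto\varepsilon(\Psi_*C)$ factors through the abelianization of $GL_r(\mathbb Z)$, which is given by the determinant. So it suffices to evaluate it on a transposition.

Equivariantly for the symmetric group $\Sigma_r$, the family $\psi(\mathbf1^{\oplus r})$ is the sum of the constant family $\mathbf1^{\oplus r}$ and a cross-term. The cross-term is supported in coordinate $\beta$. There it is $R[O]$, where $O=\{(i,j):i\ne j\}$, and its monodromy is the swap $\tau$.

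The trace of the constant family is the image of an $r$-element set in $\Omega^\infty\mathbb S$. A transposition acts on it by the loop $\eta$.

The trace of the cross-term is a composite $\mathbf1\to R[O\times O]\to\mathbf1$. The first map factors through the summand spanned by the graph of $\tau$. The second vanishes on that summand, because $\tau$ has no fixed points. The spaces of maps between $\mathbf1$ and these free permutation modules are discrete. Both statements therefore hold $\Sigma_r$-equivariantly, and this trace is equivariantly null.

Thus a transposition gives $\varepsilon(\eta)=1$. ∎

Let $\mathcal K$ be the category of smooth proper dg categories over $R$, with perfect bimodules as morphisms. The family $F_S$ gives a functor $\mathcal K\times S\to\mathbf C(\mathcal V_S)$. Applying $\operatorname{Tr}_a$ and $\operatorname{Tr}'_a$ gives
$$H:\mathcal K\to\mathcal V_S,\qquad H':\mathcal K^{op}\to\mathcal V_S.$$
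These functors agree on objects.

**Lemma 5.3.** *The homotopy classes of $H(\Phi)$ and $H'(\Phi)$ depend additively on $[\Phi]\in K_0$. Moreover, $H(\operatorname{perf}R^r)=\mathbf1^{\oplus r}$, and $H$ sends an endofunctor whose class is an integer matrix to that matrix.*

*Proof.* We first show that $H$ takes a semiorthogonal decomposition $\langle\mathcal A_1,\mathcal A_2\rangle$ to a direct sum. This can be checked on the coordinates $Y_0$ and $uY_\alpha$. We use the additivity of traces for invariant semiorthogonal decompositions [HSS, §3].

The coordinate $Y_0$ is the trace of an automorphism preserving the base-changed decomposition, so it is additive.

The coordinate $uY_\alpha$ is the trace of the swap on the tensor square. That square has an invariant decomposition with pieces
$$\mathcal A_1^{\otimes2},\qquad(\mathcal A_1\otimes\mathcal A_2)\times(\mathcal A_2\otimes\mathcal A_1),\qquad\mathcal A_2^{\otimes2}.$$
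The swap exchanges the two factors of the middle piece, so its trace there is zero.

Now apply this to the category of cofibre sequences in a smooth proper category. Checking on its two components shows that the three evaluation functors satisfy $H(\mathrm{middle})=H(\mathrm{first})+H(\mathrm{last})$. Hence $H$ is additive on cofibre sequences of bimodules. The remaining assertions follow from $H(\operatorname{perf}R)=\mathbf1$ and (5). ∎

## 6. Proof of Theorem B

Extend scalars so that $k$ is algebraically closed, and take $R=k$ except in Step 2. Replace $\mathcal A$ by $\mathcal A\times\operatorname{perf}(k^3)$, so that $r\geq3$. Choose $f,g$ as in (1). By Lemma 5.3, both $Hg$ and $H'g$ are equivalences.

Homotopy classes of paths between two points in one component of $\Omega^\infty\mathbb E_T$ form a torsor under $\pi_1\mathbb E_T$. Write $t\equiv t'$ if $\varepsilon(t-t')=0$. We compose paths from right to left.

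**Step 1: two quarter turns.** Let $\rho$ be the automorphism of $T$ with $\rho a=b$ and $\rho b=\bar a$. Let $x:\mathcal K\times T\to\mathbf C(\mathcal V_T)$ be induced by $F_T$. By naturality, $x\circ\rho\simeq\rho\circ x$.

Two applications of Lemma 4.1 give a path, natural in $\kappa\in\mathcal L\mathcal K$,
$$\sigma(\kappa):\quad\operatorname{tr}_{(\kappa,b)}\operatorname{Tr}_ax\ \simeq\ \operatorname{tr}_{\bar a}\operatorname{Tr}_{(\kappa,b)}x\ \simeq\ \operatorname{tr}_{(\kappa^{op},\bar b)}\operatorname{Tr}'_{\bar a}x.$$
In the middle term, $\operatorname{Tr}$ and $\operatorname{Tr}'$ agree because the remaining variable $S$ is a groupoid.

We only use $\kappa$ built from $K_0$-invertible morphisms between $\mathcal A_0$ and $\mathcal A$. For these, (6) identifies the endpoints:
$$\sigma(\kappa):\Psi(H\kappa)\longrightarrow\rho^2\Psi(H'\kappa^{op}).$$

For $\mathcal D\in\{\mathcal A_0,\mathcal A\}$, put $z(\mathcal D)=\Psi(H\mathcal D)$. When $\kappa=\mathrm{id}_{\mathcal D}$, the first half of $\sigma$ is a path $s_{\mathcal D}:z(\mathcal D)\to\rho z(\mathcal D)$. The second half is the same construction applied to $x\circ\rho$. Therefore
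$$\sigma(\mathrm{id}_{\mathcal D})=(\rho s_{\mathcal D})\,s_{\mathcal D}. \tag{7}$$

**Step 2: invariance under $K_0$-equivalence.** Let $\Phi$ be an endofunctor of $\mathcal D$ with $[\Phi]=[\mathrm{id}]$. By Lemma 5.3, $H\Phi$ and $H'\Phi$ are homotopic to the identity. These homotopies are unique up to homotopy, because $H\mathcal D\simeq\mathbf1^{\oplus r}$ and $\pi_1\mathbb E_S=0$.

So $\sigma(\Phi)$ determines a class of paths $z(\mathcal D)\to\rho^2z(\mathcal D)$. We claim that
$$d(\Phi):=\varepsilon\big(\sigma(\Phi)-\sigma(\mathrm{id})\big)=0. \tag{8}$$
The definition of $d$ makes sense after base change to any perfect $k$-algebra, and it commutes with further base change.

Suppose there is a triangle $U\to\Phi\to V\xrightarrow{\partial}U[1]$. Over $R=k[y^{1/2^\infty}]$, let $\Phi_y$ be the fibre of $y\partial$. Its specialization at every $y\in k^\times$ is equivalent to $\Phi$. Since $k$ is infinite, $d(\Phi_y)\in R$ is constant. Specializing at $0$ gives $d(\Phi)=d(U\oplus V)$.

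Consider the equivalence relation on perfect bimodules generated by these replacements $\Phi\sim U\oplus V$. It respects direct sums, and $U\oplus U[1]\sim0$. Its classes therefore form the group $K_0$. Thus $d(\Phi)=d(\mathrm{id})=0$, proving (8).

**Step 3: a half turn exchanges $H$ and $H'$.** Define two paths from $z(\mathcal A_0)$ to $z(\mathcal A)$:
$$t=\Psi_*(Hg),\qquad t'=\Psi_*\big((H'g)^{-1}\big).$$
Let $c$ be the path from $fg$ to $gf$ in $\mathcal L\mathcal K$. Its images under $H$ and $H'$ lie in the component of null-homotopic loops in $\mathcal L\mathcal B_r$.

Since $\pi_2\mathcal B_r=0$, evaluation identifies the fundamental groupoid of that component with the fundamental groupoid of $\mathcal B_r$. The two images of $c$ correspond to $Hg$ and to $H'f=(H'g)^{-1}$. Naturality of $\sigma$ along $c$, together with (8), gives
$$\sigma(\mathrm{id}_{\mathcal A})\;t\;\sigma(\mathrm{id}_{\mathcal A_0})^{-1}\equiv\rho^2t'. \tag{9}$$

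**Step 4: a half turn is a square.** There is $m\in\pi_1\mathbb E_T$ with
$$s_{\mathcal A}\,t\,s_{\mathcal A_0}^{-1}=\rho t+m.$$
By (7), the left side of (9) equals $\rho^2t+\rho m+m$. Since $\varepsilon$ is invariant,
$$\varepsilon(\rho m+m)=2\varepsilon(m)=0.$$
Hence $t\equiv t'$. In other words,
$$\varepsilon\big(\Psi_*(H'g\circ Hg)\big)=0.$$

By (5), $H'g\circ Hg\simeq H(g^Lg)$. By Lemma 5.3, this is the integer matrix $[g^Lg]$. Since $g^Lg$ is left adjoint to $g^Rg$, that matrix is the transpose of the Euler matrix. Lemma 5.2 now gives $\det\chi_{\mathcal A}=1$. ∎

## 7. Proof of Theorem A

Sufficiency in both parts is proved in [ALPS]. It remains to show that a Morita equivalence forces $\Delta(E)=\Delta(F)$.

Deleting a source preserves $\Delta$ and the Morita class [ALPS]. After repeated deletion, pure infinite simplicity implies that both graphs are strongly connected, contain a cycle, and are not single cycles. Their spectral radii therefore exceed 1.

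Both algebras have centre $k$ [AAS], so the equivalence induces an automorphism of $k$. Since the algebras are defined over the prime field, we may twist by this automorphism and assume that the equivalence is $k$-linear. We then extend scalars to $\bar k$.

The $K_0$-groups give $|\Delta(E)|=|\Delta(F)|$. If this number is zero, we are done. Otherwise, Theorems C and B give $\Delta(E)\Delta(F)>0$, so $\Delta(E)=\Delta(F)$.

For $L_2$ and $L_{2-}$ the determinants are $-1$ and $+1$, so these algebras are not Morita equivalent over $k$. A Morita equivalence over $\mathbb Z$ would reduce to one over $\mathbb F_2$. ∎
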